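# Shift operators and locus configurations: the case of real hyperplanes

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a root system with even multiplicities, a differential shift operator produces the hypergeometric functions from exponentials. The weighted hyperplane arrangements whose Schrödinger operator admits such an operator are the locus configurations of Chalykh, Feigin and Veselov. We classify the real locus configurations of rank at least three. An irreducible one is either a Coxeter configuration or a member of one of the two known deformed families. We deduce the corresponding classification for trigonometric potentials.

## 1. Introduction

Let $\mathfrak a$ be a real Euclidean space with Laplace operator $L_{\mathfrak a}$. A *configuration* is a finite set $\mathcal A\subset\mathfrak a\setminus\{0\}$ of pairwise non-proportional vectors, called roots, with positive integer multiplicities $k_\alpha$. Roots are considered up to sign. The *rank* of $\mathcal A$ is the dimension of its span. We call $\mathcal A$ *irreducible* if it is not the union of two nonempty orthogonal subsets. Its rational and trigonometric potentials are

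$$u^{\rm rat}(x)=\sum_{\alpha\in\mathcal A}\frac{k_\alpha(k_\alpha+1)\langle\alpha,\alpha\rangle}{\langle\alpha,x\rangle^2},\qquad u^{\rm tr}(x)=\sum_{\alpha\in\mathcal A}\frac{k_\alpha(k_\alpha+1)\langle\alpha,\alpha\rangle}{\sinh^2\langle\alpha,x\rangle}.$$

A *shift operator* for either potential $u$ is a differential operator $D$, with meromorphic coefficients and leading term $\prod_\alpha\partial(\alpha)^{k_\alpha}$, such that

$$(L_{\mathfrak a}-u)\circ D=D\circ L_{\mathfrak a}.$$

It turns exponentials into eigenfunctions of $L_{\mathfrak a}-u$. The basic existence result is the following (see [Op], [H], [CV1]).

**Theorem 1.1.** *If $\pm\mathcal A$ is a reduced root system and $k$ is invariant under its Weyl group, then $u^{\rm tr}$ has a shift operator. The same holds for $u^{\rm rat}$ and any finite reflection group.*

For a root system, $L_{\mathfrak a}-u^{\rm tr}$ is conjugate, up to an additive constant, to the Heckman–Opdam Laplacian with the even multiplicities $m_\alpha=2k_\alpha+2$. Ólafsson and Pasquale [OP] used the shift operator to obtain explicit formulas for the $\Theta$-spherical functions and to reduce their Paley–Wiener theorem to the Euclidean one. The same mechanism yields Huygens' principle [BOP]. In this paper we determine for which configurations this mechanism exists.

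**Definition 1.2 (Locus configuration).** Suppose that, for every polar hyperplane $H$ of $u$, the function $u(x)-u(r_Hx)$ vanishes to order at least $2k_\alpha+1$ at the generic points of $H$. Here $r_H$ is the orthogonal reflection in $H$, and $\alpha$ is the root normal to $H$. Then $\mathcal A$ is called a *locus configuration* if $u=u^{\rm rat}$, and a *trigonometric locus configuration* if $u=u^{\rm tr}$. In the second case the polar hyperplanes are given by $\langle\alpha,x\rangle\in i\pi\mathbb Z$.

A shift operator exists if and only if this condition holds; see [C1], [CFV2, §§2–3] and, for trigonometric potentials, [C2]. Our proofs use only Definition 1.2. The following locus configurations are known in every rank $l$ (see [CFV1], [CFV2]).

(a) The *Coxeter configurations*, in which every reflection $r_\alpha$ preserves the hyperplanes and their multiplicities.

(b) The configurations $A_l(k)$, for integers $k\ge2$. The roots are $e_i-e_j$, of multiplicity $k$, and $e_i-\sqrt k\,e_{l+1}$, of multiplicity $1$. Here $i\ne j$ run over $1,\dots,l$.

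(c) The configurations $C_l(p,q)$, for integers $p>q\ge0$ such that $k=(2p+1)/(2q+1)$ is an integer. The roots are
$$e_i\pm e_j,\qquad 2e_i,\qquad 2\sqrt k\,e_l,\qquad e_i\pm\sqrt k\,e_l,$$
of multiplicities $k,p,q,1$ respectively. Here $i\ne j$ run over $1,\dots,l-1$, and a root of multiplicity $0$ is omitted.

Our main result says that this list is complete. In the rational case the lengths of the roots play no role.

**Theorem 1.3 (Classification theorem).** *An irreducible locus configuration of rank $l\ge3$ in a real Euclidean space is, up to isometry and rescaling of the roots, a Coxeter configuration, $A_l(k)$ or $C_l(p,q)$.*

**Theorem 1.4.** *An irreducible trigonometric locus configuration of rank $l\ge3$ in a real Euclidean space is a reduced root system with invariant multiplicities or, up to isometry and a common scalar factor, $A_l(k)$ or $C_l(p,q)$.*

Allowing affine hyperplanes in Theorem 1.3 gives nothing new; see Appendix B.

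The problem of describing all locus configurations was raised in [CFV2], where it is tied to Hadamard's problem. By [CFV2, Theorem 6.1], the operator $\Box_{d+1}+u^{\rm rat}$ of a locus configuration satisfies Huygens' principle for large odd $d$. Conversely, a time-independent Huygens potential which is homogeneous of degree $-2$ and has rational Hadamard coefficients comes from a possibly complex locus configuration. Theorem 1.3 therefore lists all such potentials with real polar hyperplanes, up to orthogonal summands of rank at most two.

To our knowledge, no classification in rank at least three was known without a symmetry assumption. In rank two, the locus configurations are given by the Wronskian formula of Berest and Lutsenko ([BL], [CFV2]). Real planar families were studied by Muller [M] and by Feigin and Johnston [FJ]. For the latter families, the equilibrium equations, Darboux transformations and orthogonal polynomials used below already appear in [FJ]. Further examples exist if one admits complex hyperplanes or non-integer multiplicities; see [CV2] and [BC]. We do not classify those, and in rank two we give a criterion rather than a list.

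The first step of the proof is of independent interest. Let $\mathcal A'$ be obtained from $\mathcal A$ by lowering every multiplicity by one and discarding the roots whose multiplicity becomes zero.

**Theorem 1.5.** *If $\mathcal A$ is a locus configuration in a real Euclidean space, then so is $\mathcal A'$.*

This is proved in Section 3 by following the phase of a Floquet solution along the real axis. It allows an induction on the multiplicities and gives the angle restrictions of Section 4. In rank three these restrictions determine the triangulation cut out on the unit sphere (Sections 5 and 6). Triangulations were used in a similar spirit, for a different class of real arrangements, by Panov [P]. The case of higher rank follows from that of rank three.

## 2. Preliminaries

Until Section 8 we work with the rational potential and take the roots to be unit vectors. Definition 1.2 then reads

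$$\sum_{\beta\ne\alpha}\frac{k_\beta(k_\beta+1)\langle\alpha,\beta\rangle^{2j-1}}{\langle\beta,x\rangle^{2j+1}}=0\qquad(x\in\alpha^\perp,\ 1\le j\le k_\alpha).\tag{2.1}$$

**Lemma 2.1** ([CFV2]). *$\mathcal A$ is a locus configuration if and only if $\mathcal A\cap X$ is one for every two-dimensional subspace $X$.*

*Proof.* Two terms of (2.1) have the same pole on $\alpha^\perp$ exactly when their roots span the same plane with $\alpha$. Terms with different poles are linearly independent. ∎

Hence the intersection of a locus configuration with any subspace is again one. So are its irreducible components, and so are orthogonal unions of locus configurations. We call a root, or its hyperplane, a *mirror* if its reflection preserves $\mathcal A$ with its multiplicities.

We shall use some spherical trigonometry. The area of a triangle is the excess of its angle sum over $180^\circ$. If the angles are $A,B,C$, the side $c$ opposite $C$ satisfies

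$$\cos c\,\sin A\sin B=\cos C+\cos A\cos B.\tag{2.2}$$

In particular, a right triangle with other angles $a,b$ satisfies

$$\cos(\text{leg opposite }a)=\frac{\cos a}{\sin b},\qquad \cos(\text{hypotenuse})=\cot a\cot b.\tag{2.3}$$

By (2.2), a triangle without obtuse angles has sides at most $90^\circ$. The sides are less than $90^\circ$ unless there are two right angles.

## 3. Lowering the multiplicities

Consider a planar configuration, given by lines with distinct polar angles $\varphi_j\in\mathbb R/\pi\mathbb Z$ and multiplicities $k_j$. Set

$$N=\sum_jk_j,\quad Q=\prod_j\sin^{k_j}(\varphi-\varphi_j),\quad U=\sum_j\frac{k_j(k_j+1)}{\sin^2(\varphi-\varphi_j)},\quad V=\sum_j\frac{k_j(k_j-1)}{\sin^2(\varphi-\varphi_j)}.$$

The potential is $|x|^{-2}U(\varphi)$. The locus condition says that, for each $j$, the odd part of $U(\varphi_j+t)$ is $O(t^{2k_j+1})$.

**Theorem 3.1.** *A real planar configuration $\mathcal A$ is a locus configuration if and only if $\mathcal A'$ is one and*

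$$\sum_{i\ne j}k_i\cot(\varphi_j-\varphi_i)=0\qquad\text{for all }j.\tag{3.1}$$

*In this case*

$$-Q''+VQ=N^2Q.\tag{3.2}$$

*Proof.* Put $w=Q'/Q$. The function $w^2-w'-U$ is $\pi$-periodic and tends to $-N^2$ as $\operatorname{Im}\varphi\to\pm\infty$. It has at most simple poles, and its residue at $\varphi_j$ is $2k_j$ times the sum in (3.1). So (3.1) is equivalent to $w^2-w'=U-N^2$. This identity says that $1/Q$ solves

$$-\psi''+U\psi=s^2\psi\tag{3.3}$$

with $s=N$. It also gives $w^2+w'=V-N^2$, which is (3.2).

Assume (3.1), and let $ct^{2h}$ be the lowest even term of $w(\varphi_j+t)$, with $h=\infty$ if there is none. Modulo $O(t^{2h+1})$, the odd parts of $U$ and $V$ are
$$2(k_j-h)c\,t^{2h-1}\qquad\text{and}\qquad 2(k_j+h)c\,t^{2h-1}.$$
Thus the locus conditions at $\varphi_j$ for $\mathcal A$ and for $\mathcal A'$ both mean $h\ge k_j$. It remains to show that $1/Q$ solves (3.3) with $s=N$ whenever $\mathcal A$ is a locus configuration.

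*The Floquet solution.* The exponents of (3.3) at $\varphi_j$ are $-k_j$ and $k_j+1$. By the locus condition, the Frobenius recursion produces no logarithm, so all solutions are meromorphic (cf. [DG, Proposition 3.3]). Put $z=e^{2i\varphi}$ and $z_j=e^{2i\varphi_j}$, and expand $U=\sum_{n\ge1}U_nz^n$ for $|z|<1$. For $s>0$ there is a solution
$$\psi_s=e^{is\varphi}R_s(z),\qquad R_s=\sum_{n\ge0}c_nz^n,\qquad c_0=1,\qquad 4n(n+s)c_n=-\sum_{h=1}^nU_hc_{n-h}.$$

The function $R_s$ is meromorphic on $\mathbb C$, and $z=\infty$ is a regular singular point of the equation. Hence $R_s$ is rational. Its degree $d$ at infinity satisfies $(s+2d)^2=s^2$. Therefore
$$p_s(z)=R_s(z)\prod_j(1-z/z_j)^{k_j}$$
is a polynomial of degree $N$ or $N-s$. By the recursion, $p_s$ is continuous in $s>0$ and tends to $\prod_j(1-z/z_j)^{k_j}$ as $s\to\infty$. Moreover,

$$Q\psi_s=\text{const}\cdot e^{i(s-N)\varphi}p_s(e^{2i\varphi}).\tag{3.4}$$

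*For large $s$, all zeros of $p_s$ lie in $|z|>1$.* Fix $j$ and put $k=k_j$. Write the $k$ zeros tending to $z_j$ as $e^{2i(\varphi_j+\xi_a/s)}$, with $\xi_a=o(s)$. Locally uniformly in $\xi\ne0$,
$$\psi_s(\varphi_j+\xi/s)=e^{is\varphi_j}e^{i\xi}\prod_{a=1}^k(1-\xi_a/\xi)\,(1+o(1)).$$
Divide by the largest coefficient of the polynomial $\prod_a(1-\xi_aX)$. Every subsequential limit is then a nonzero solution $e^{i\xi}q(1/\xi)$ of
$$-y''+k(k+1)\xi^{-2}y=y,$$
with $q$ a polynomial. Such a solution is a multiple of $\xi^{1/2}H^{(1)}_{k+1/2}(\xi)$, for which $q(0)\ne0$ and $\deg q=k$. So the $\xi_a$ converge to the $k$ zeros of this Hankel function. These lie in $\operatorname{Im}\xi<0$, because the Macdonald function $K_{k+1/2}$ has no zeros in the closed right half-plane [W, §15.7]. The assertion follows.

*The phase.* Suppose $\deg p_s=N$. Then $\psi_s$ grows as $\operatorname{Im}\varphi\to-\infty$, whereas the solution $\overline{\psi_s(\bar\varphi)}$ decays. The two solutions are independent, so $\operatorname{Im}(\psi_s'\overline{\psi_s})$ is a nonzero constant on $\mathbb R$.

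It follows that $Q\psi_s$ has no real zero. Indeed, a zero at $\varphi_j$ would force $\psi_s$ to have exponent $k_j+1$ there, and any real zero of $\psi_s$ makes this constant vanish. It also follows that the argument of $Q\psi_s$ is strictly monotone. By (3.4), its increment over $[0,\pi]$ is

$$\pi\big(s-N+2\nu(s)\big)\ne0,\tag{3.5}$$

where $\nu(s)$ is the number of zeros of $p_s$ in $|z|<1$.

For $s>N$ we necessarily have $\deg p_s=N$. Suppose that $\deg p_N=N$ as well. Then no $p_s$ with $s\ge N$ vanishes on the unit circle, so $\nu$ is constant on $[N,\infty)$. It is zero for large $s$, and this contradicts (3.5) at $s=N$. Hence $p_N$ is constant, and $\psi_N$ is a multiple of $1/Q$. ∎

Theorem 1.5 follows from Theorem 3.1 and Lemma 2.1.

## 4. Some remarks on planar configurations

Call a line *light* if its multiplicity is $1$, and *heavy* otherwise. The heavy lines are those of $\mathcal A'$. A *sector* is the angle between two consecutive lines. It is *light* if both lines are light.

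**Lemma 4.1.** *Let $\mathcal A$ be a planar locus configuration with at least two lines.*

(a) *If there are two lines, they are orthogonal. Otherwise every sector is less than $90^\circ$. The same applies to $\mathcal A'$ if it has at least two lines.*

(b) *If the reflection in a line of $\mathcal A$ preserves $\mathcal A'$ with its multiplicities, then this line is a mirror of $\mathcal A$. In particular, the lines are equally spaced if all are light.*

*Proof.* Suppose a sector is at least $90^\circ$. Then all terms of (3.1) for one of its sides have the same sign, so they all vanish. This gives (a).

For (b), note that $V$ is symmetric about the line $\varphi_j$. Up to a factor, $Q$ is the only solution of (3.2) vanishing to order $k_j$ there. So its zeros are symmetric, with their multiplicities. ∎

Suppose $\mathcal A$ consists of a line of multiplicity $k$, the perpendicular line with multiplicity $k'\ge0$, and two light lines at angles $\pm\theta$ to the first. Then (3.1) reads $k\cot\theta-k'\tan\theta+\cot2\theta=0$, that is,

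$$\cos^2\theta=\frac{2k'+1}{2k+2k'+2}.\tag{4.1}$$

We say that $\mathcal A$ has *type $(k;n)$* if it has one heavy line, of multiplicity $k$, and $n\ge1$ light lines. Place the heavy line at $\varphi=0$. The light lines are symmetric about $90^\circ$, and they are the zeros of the solution of (3.2) with $N=k+n$. By Sturm's comparison theorem, the sector next to the heavy line decreases with $n$. It equals $90^\circ$ for $n=1$. By (4.1) with $k'=0$ and $k'=1$, a light sector $\gamma$ satisfies

$$\cos\gamma=\frac k{k+1}\quad(n=2),\qquad\qquad\sin^2\gamma=\frac3{2k+4}\quad(n=3).\tag{4.2}$$

The next lemma is proved in Appendix A.

**Lemma 4.2.** *Let $\gamma$ be a light sector of a planar locus configuration.*

(a) *If there are at least two heavy lines, then $\gamma<30^\circ$.*

(b) *In type $(k;n)$ with $n\ge3$ one has $\gamma<41^\circ$.*

(c) *In type $(k;n)$ with $n\ge4$ the light sectors are not all equal.*

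Put $\gamma_0=\arccos\frac23=48.18\ldots^\circ$. In the presence of a heavy line, a light sector is therefore either $\gamma_0$, in type $(2;2)$, or at most $\arccos\frac34=41.40\ldots^\circ$.

## 5. The rank-three case: light cells

In this section and the next, $\mathcal A$ is an irreducible locus configuration of rank three in $\mathbb R^3$. Its planes meet the unit sphere in great circles, which we call *lines*. They cut the sphere into *cells*. The lines through a vertex form a planar locus configuration. A vertex is *pure* if all lines through it are light, and *mixed* otherwise. A cell is *light* if all its sides are.

**Lemma 5.1.** *Every cell is a triangle with no obtuse angle and at most one right angle.*

*Proof.* By Lemma 4.1(a) and the Gauss–Bonnet formula, a cell has at most three vertices. It has exactly three, because the rank is three.

Suppose a cell has two right angles on a line $e$. Its third vertex is then a pole $o$ of $e$. The next cell around $o$ also has a side on $e$, and hence two right angles. Going around $o$, we find that all other lines are perpendicular to $e$. This contradicts irreducibility. ∎

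We prove Theorem 1.3 in rank three by induction on the largest multiplicity. If all lines are light, they are mirrors by Lemma 4.1(b). Otherwise, Theorem 1.5 and the induction hypothesis leave three cases.

- **(I)** There is a point $o$ such that every heavy line passes through $o$ or is the *equator* $o^\perp$.
- **(II)** $\mathcal A'$ is a Coxeter configuration of type $A_3$, $B_3$ or $H_3$.
- **(III)** $\mathcal A'$ is $A_3(k)$ or $C_3(p,q)$.

The regions cut out by the heavy lines alone will be called *chambers*. A chamber is a hemisphere, a lune or a triangle, and its angles are at most $90^\circ$. A triangular chamber has sides at most $90^\circ$. In cases (II) and (III) they are less than $90^\circ$.

**Lemma 5.2.**

(a) *In case (I), the reflection in a heavy line preserves the set of lines missing $o$, with their multiplicities.*

(b) *Suppose that $\mathcal A$ and another locus configuration have the same lines missing a point $o$, with the same multiplicities, and that the normals of these lines span $\mathbb R^3$. Then the two configurations coincide.*

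(c) *Suppose two heavy lines of the same multiplicity $m$ meet at an angle with rational cosine $c\in[0,1)$. Then either $c\in\{0,\frac12\}$, or $m=2$ and $c>\frac12$.*

*Proof.* (a) A vertex other than $\pm o$ lies on at most two heavy lines, and these are orthogonal. Apply Lemma 4.1(b).

(b) Let $\ell$ be a great circle through $o$. Choose a line $\beta$ which misses $o$ and is not perpendicular to $\ell$. Equation (3.1) for $\beta$ at the point $\beta\cap\ell$ determines the multiplicity of $\ell$, counted as zero if $\ell$ is absent.

(c) If the two reflections generate a finite group, then $2c$ is an algebraic integer, so $c\in\{0,\frac12\}$. The group is finite in case (II). It is finite in case (I) by (a), since some line other than the equator misses $o$. It is also finite in case (III) when $m\ge3$, since both lines are then mirrors of $\mathcal A'$. Finally, by inspection, two roots of multiplicity one in $A_3(k)$ or $C_3(p,q)$ have $c=0$ or $c\ge\frac12$. ∎

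**Proposition 5.3.** *If there is a light cell, then $\mathcal A=C_3(1,0)$.*

*Proof.* Suppose every light cell had only pure vertices. Then all neighbours of a light cell would be light, and there would be no heavy line. So some light cell $T$ has a mixed vertex.

By Section 4, a light sector is $90^\circ$ or at most $60^\circ$. Hence a light cell has a right angle, at a pure vertex, and two other angles $a\ge b$ with $a+b>90^\circ$. By the remark after Lemma 4.2, either
$$a=60^\circ,\qquad\text{or}\qquad a=\gamma_0\ \text{ and }\ b\in\{45^\circ,\gamma_0\}.$$
Light sectors of $60^\circ$ and $45^\circ$ occur only at pure vertices.

Let $v,x_1,x_2$ be the vertices of $T$ with angles $90^\circ,a,b$. Let $x_3$ and $x_4$ be the other neighbours of $v$ on the lines $vx_1$ and $vx_2$. Let $\beta_1,\beta_2,\beta_3$ be the inward unit normals of the sides $vx_2$, $vx_1$, $x_1x_2$. Thus
$$\langle\beta_1,\beta_2\rangle=0,\qquad\langle\beta_2,\beta_3\rangle=-\cos a,\qquad\langle\beta_1,\beta_3\rangle=-\cos b.$$
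Let $y$ be the third vertex of the other cell on $x_1x_2$. We denote a line and its normal by the same letter.

*Step 1: $a\ne\gamma_0$.* Otherwise $x_1$ has type $(2;2)$, with heavy line $\alpha=\sqrt{3/2}\,(\beta_2+\beta_3)$.

Suppose $b=45^\circ$. The sides of the cell $x_1x_2y$ at $y$ are $\alpha$ and $\beta_1+\sqrt2\beta_3$. Its angle at $y$ therefore has cosine $1/\sqrt{12}$ and exceeds $73^\circ$. The next cell around $x_2$ has angle $45^\circ$ at $x_2$, so its angle at $y$ exceeds $45^\circ$. These two sectors are separated by a light line and add up to more than $90^\circ$. By Lemma 4.1(a), $\alpha$ is the only heavy line through $y$. But in type $(2;n)$ the sector next to the heavy line has cosine $0$ or at least $1/\sqrt6$. This is a contradiction.

Suppose $b=\gamma_0$. The angles of the cell $vx_1x_4$ at $x_1$ and $x_4$ have squared cosines $\frac16$ and $\langle\alpha,\beta_1\rangle^2=\frac23$. By (2.3), $|vx_4|=45^\circ$. In the same way $|vx_3|=45^\circ$. So the angle of the cell $vx_3x_4$ at $x_4$ has squared cosine $\frac13$. This angle exceeds $\gamma_0$, and hence $x_3x_4$ is heavy. The two angles at $x_4$ add up to $90^\circ$. Now (4.1) gives $\frac23=\frac{2k'+1}{2k'+6}$, that is $k'=\frac92$, which is impossible.

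*Step 2: if $a=60^\circ$, then $x_2$ has type $(3;2)$ or $(5;2)$.* The vertex $x_2$ is mixed and $b>30^\circ$, so $x_2$ has some type $(k;n)$.

Suppose $n\ge3$, and consider a light sector $b'$ at $x_2$ adjacent to $b$. Its cell is light, because the third side passes through $v$ or $x_1$. Since $b'<41^\circ$, the other two angles of this cell are $90^\circ$ and $60^\circ$. Formula (2.3), applied to the side shared with $T$, gives $b'=b$. Repeating the argument, we see that all light sectors at $x_2$ are equal. By Lemma 4.2(c), $n\le3$.

By (4.2) and $b>30^\circ$, either $n=2$ and $2\le k\le6$, or $n=3$ and $k\in\{2,3\}$. The corresponding values of $\sin^2b$ are
$$\tfrac59,\ \tfrac7{16},\ \tfrac9{25},\ \tfrac{11}{36},\ \tfrac{13}{49};\qquad\tfrac38,\ \tfrac3{10}.$$
They are distinct, and none of them occurs at a pure vertex.

The cell $vx_1x_4$ is light and is the mirror image of $T$ in $\beta_2$. So $x_4$ has the same type as $x_2$. The cells $vx_2x_3$ and $vx_4x_3$ are mirror images as well. Thus the two sectors adjoining $\beta_1$ agree at $x_2$ and $x_4$. It follows that the heavy lines $\alpha$ through $x_2$ and $\alpha'$ through $x_4$ are mirror images in $\beta_2$.

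Let $\omega$ be the angle between $\alpha$ and $\beta_1$. By (2.3),
$$|\langle\alpha,\beta_2\rangle|=\cos|vx_2|\,\sin\omega=\frac{\sin\omega}{2\sin b},\qquad c:=|\langle\alpha,\alpha'\rangle|=\Big|1-\frac{\sin^2\omega}{2\sin^2b}\Big|.$$
For $n=3$ we have $\omega=90^\circ$ or $\omega=90^\circ-b$. This gives $c\in\{\frac13,\frac16\}$ when $k=2$, and $c\in\{\frac23,\frac16\}$ when $k=3$. For $n=2$ we have $\omega=90^\circ-b/2$ and $c=|k-3|/4$. Lemma 5.2(c) leaves only $n=2$ with $k\in\{3,5\}$.

*Step 3: conclusion.* Now $\alpha=\sqrt{(k+1)/2}\,(\beta_1+\beta_3)$, and $x_3,x_2,y$ are consecutive vertices on $\alpha$. The line $x_1y$ is $\beta_2+\beta_3$. The triangle $x_3x_1y$ has angle $120^\circ$ at $x_1$. Its angles at $x_3$ and $y$ have cosines
$$\sqrt{\frac{k+1}8}\qquad\text{and}\qquad\frac{k-1}{\sqrt{8(k+1)}}.$$
By (2.2), $\cos|x_3y|$ has the sign of $k-5$. The lines $\alpha,\alpha'$ bound a chamber with a corner at $x_3$. Its angle there is $90^\circ$ for $k=3$ and $60^\circ$ for $k=5$.

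Suppose $k=5$. The sector at $y$ next to $\alpha$ has squared cosine $\frac13$. The following sector at $y$ belongs to a cell with angle $60^\circ$ at $x_1$, so it exceeds $30^\circ$.

- If $\alpha$ is the only heavy line through $y$, this cell is light. By Step 2, $y$ has type $(5;2)$. The squared cosine would then be $\frac1{12}$.
- Otherwise $x_3y$ is a side of a chamber and has length $90^\circ$. So we are in case (I), with $o=\pm x_3$, and $y$ lies on exactly two heavy lines. By Lemma 4.2(a), each quadrant at $y$ contains one light line. Then (4.1) gives $k'=\frac94$.

Both alternatives are impossible, so $k=3$. Then $|x_3y|>90^\circ$, and the chamber is a lune of angle $90^\circ$. Hence $\alpha,\alpha'$ are the only heavy lines, and both are mirrors.

Put $o=x_3$. On the quarter of $\alpha$ which starts at $o$ and passes through $x_2$, the only vertex besides $o$ is $x_2$. So the lines missing $o$ are the images of $\beta_1$ and $\beta_3$ under the group generated by $r_\alpha,r_{\alpha'}$. In an orthonormal basis beginning with $\alpha,\alpha'$, their normals are $(\pm1,\pm1,\sqrt6)/\sqrt8$. After a rotation by $45^\circ$ about $o$, these are the lines of $C_3(1,0)$ missing $e_3$. Lemma 5.2(b) finishes the proof. ∎

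## 6. The rank-three case: no light cells

Assume now that every cell has a heavy side. Let $\Delta$ be a chamber crossed by a light line. A boundary vertex of $\Delta$ other than a corner has some type $(k;n)$. We call it a *foot* if $n=1$. By Lemma 5.1, two feet are never adjacent.

**Lemma 6.1.** *If $\Delta$ has an interior vertex, then $\mathcal A$ is a Coxeter configuration of type $B_3$.*

*Proof.* An interior vertex $v$ is pure, so each cell at $v$ has its opposite side on $\partial\Delta$. Thus these cells fill $\Delta$, and every boundary vertex is a corner or a foot. The number of boundary vertices is even, at least four, and at most twice the number of corners. If it were four, the angles at $v$ would be right angles, so there would be no feet and four corners. Hence three corners alternate with three feet.

The angles at $v$ are then $60^\circ$, and the six cells are congruent. So $\Delta$ is equilateral, with angles greater than $60^\circ$ which are bisected by light lines.

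In cases (II) and (III), each chamber has exactly one right angle, with one exception in $C_3(p,0)$. The exceptional chambers are those bisected by $e_3^\perp$, and they have an angle $\arccos\frac p{p+1}\le60^\circ$. To see this, note that rescaling the last coordinate turns the arrangements in (III) into $A_3$, $B_3$, or $B_3$ with $e_3^\perp$ removed.

So we are in case (I), and $\Delta$ is an octant. Its sides are mirrors, and their multiplicities agree by (4.1). Together with the bisectors they form $B_3$. ∎

Assume from now on that $\Delta$ has no interior vertex. Its light edges, which we call *chords*, then triangulate it by diagonals. Since chords are shorter than $90^\circ$, $\Delta$ is not a hemisphere. No cell has three chords as sides, so the cells form a chain, and consecutive chords share an endpoint. The two end cells correspond exactly to the corners which meet no chord. Thus a triangular $\Delta$ has exactly one corner meeting a chord. We denote this corner by $c$.

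**Lemma 6.2.** *A boundary vertex other than a corner meets at most three chords. If it meets three, then $\Delta$ is a lune and the middle chord lies on its equator.*

*Proof.* Let $x$ meet $n\ge3$ chords, and let $xy$ be one of the $n-2$ inner ones. In both cells adjoining $xy$, the side opposite $x$ is heavy. So $y$ meets no other chord.

If $y$ were a corner, the six angles of these two cells would add up to less than $2\cdot41^\circ+3\cdot90^\circ<360^\circ$. Hence $y$ is a foot. Since feet are not adjacent, $n=3$. The chord $xy$ is then perpendicular to two sides of $\Delta$. So $x$ is at distance $90^\circ$ from their common corner, which is possible only in a lune. ∎

Leave aside the equatorial chord, if there is one. The remaining chords make equal angles with the side at each non-corner vertex, so they join into billiard paths.

In a lune they form a single path from a foot to a foot. In a triangle, a chord from $c$ is either an altitude, or is continued into one of the two parts into which it cuts $\Delta$. Since chords do not cross, the continuation bounces between the two sides at another corner until it ends at a foot.

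Consider such a path, read from a foot, between the two sides at a corner $o$ of angle $\gamma$. In a lune we start from the foot in the end cell at $o$. That cell has only one right angle, so $\gamma<90^\circ$. Number the vertices of the path $0,1,\dots,d$, and let $r<90^\circ$ be the distance from $o$ to the foot.

Unfolding turns the path into an arc of a great circle, with vertex $j$ at longitude $j\gamma$ about $o$. The angle $\theta_j$ between the path and the side at vertex $j$ satisfies

$$\cos^2\theta_j=\cos^2r\,\sin^2(j\gamma).\tag{6.1}$$

The arc reaches distance $90^\circ$ from $o$ at longitude $90^\circ$. So in a triangle, where the path ends at $c$,

$$d\ge2,\qquad d\gamma\le90^\circ,\qquad d\gamma=90^\circ\iff|oc|=90^\circ.\tag{6.2}$$

**Proposition 6.3.** *Theorem 1.3 holds in rank three.*

*Proof.* By Proposition 5.3 and Lemma 6.1, we may assume that there are no light cells and that no chamber has an interior vertex.

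*Case (I).* By irreducibility there is a light line. Let $\Delta$ be a chamber which it crosses. Then $\Delta$ is a lune, or the half of a lune cut off by a heavy equator, and we may take $o$ as its apex.

In the second situation $c$ lies on the equator and $\gamma<90^\circ$, since chords are shorter than $90^\circ$. The perpendicular from $c$ to the opposite side is the equator, which is not a chord. By (6.2), every chord from $c$ is therefore continued towards $o$. Two such continuations would force two chords to cross. So in both situations there is a single path, and $o$ is its corner.

Let $k_0\ge2$ be the multiplicity of the side containing vertex $0$, and $k_1\ge2$ that of the other side. Let $k'\ge0$ be the multiplicity of the equator. By (4.1) and (6.1), at every vertex $j$ of the path which is not a foot,

$$\cos^2r\,\sin^2(j\gamma)=\begin{cases}\dfrac{2k'+1}{2k_j+2k'+2}&\text{if the vertex is on the equator,}\\[3mm]\dfrac1{2k_j+2}&\text{otherwise,}\end{cases}\tag{6.3}$$

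where the index of $k_j$ is read modulo $2$.

If vertex $3$ exists and is not a foot, compare $j=1$ with $j=3$. Either $\sin^23\gamma=\sin^2\gamma$ or $3\gamma=90^\circ$, so $\gamma$ is $45^\circ$ or $30^\circ$. Otherwise, either $\Delta$ is a triangle with $d=2$ and $\gamma=45^\circ$, or it is a lune with $d=3$ and $\gamma=60^\circ$. We solve (6.3) for these three angles.

- For $\gamma=30^\circ$ we get $k_1+1=3(k_0+1)$ and $k'=\frac32+\frac3{k_1-1}$. Since $k_1\ge8$, the number $k'$ is not an integer.
- For $\gamma=45^\circ$ we get $\cos^2r=\frac1{k_1+1}$ and $k_1=\frac{2k_0+1}{2k'+1}$.
- For $\gamma=60^\circ$ we get $k_0=k_1$ and $\cos^2r=\frac2{3(k_0+1)}$. The equator is absent, since no vertex of the path lies on it.

Every line missing $o$ crosses the full lune containing $\Delta$. By Lemma 5.2(a), these lines are therefore the equator, if present, and the images of the line of the first chord under the group generated by the reflections in the sides of $\Delta$. For $\gamma=45^\circ$ they are the corresponding lines of $C_3(k_0,k')$, and for $\gamma=60^\circ$ those of $A_3(k_0)$. Lemma 5.2(b) identifies $\mathcal A$.

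*Case (II).* All heavy lines are mirrors by Lemma 4.1(b). If there is no light line, we are done. Otherwise take a chamber $\Delta$ crossed by one. Its angles are $90^\circ$, $60^\circ$ and $\gamma_1\in\{60^\circ,45^\circ,36^\circ\}$.

By (6.2), a bouncing path needs a corner of less than $45^\circ$, hence $\gamma_1=36^\circ$. By (4.1), its first chord would cut off a triangle with angles $36^\circ$, $90^\circ$ and more than $65^\circ$. This triangle has larger area than $\Delta$, which is absurd.

So the only chord is an altitude, necessarily from the right angle. By (2.3), one of the two parts of the right angle has squared tangent $4\cos^2\gamma_1$, that is $1$, $2$ or $(3+\sqrt5)/2$. By (4.1), this number is a quotient of odd integers. Thus $\mathcal A'$ has type $A_3$, and $\mathcal A$ is a Coxeter configuration of type $B_3$.

*Case (III).* Let $k\ge2$ be the parameter of $\mathcal A'$, and let $e_*$ be the last basis vector. Consider the chamber $\Delta$ whose inward normals are $\sqrt k\,e_*-e_1$, $e_1-e_2$, and either $e_2-e_3$ (for $A_3$) or $e_2$ (for $C_3$). Its angles are $90^\circ$, then $60^\circ$ or $45^\circ$, and an acute angle $\theta$ with $\cos^2\theta=1/(2k+2)$.

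At the last corner, the heavy lines have polar angles $0,\theta,-\theta$, and their multiplicities in $\mathcal A$ are $k+1,2,2$. Suppose no light line enters $\Delta$ there. By Lemma 4.1(b), all light lines at this vertex then have polar angles $\varphi_i\in(\theta,180^\circ-\theta)$. Take (3.1) at $\theta$ for $\mathcal A$, and subtract twice the same equation for $\mathcal A'$. We obtain
$$(1-k)\cot\theta-\sum_i\cot(\varphi_i-\theta)=0.$$
This is impossible, because $0<\varphi_i-\theta<90^\circ$.

Hence this corner is $c$. The perpendicular from it to the opposite side is itself a side of $\Delta$, and (6.2) excludes a bouncing path. So case (III) does not occur. ∎

## 7. Conclusion of the proof of the classification theorem

Let $\mathcal A$ be irreducible of rank at least three, and suppose that a root $\beta$ is not a mirror. A *$\beta$-plane* is a plane spanned by $\beta$ and another root not orthogonal to $\beta$.

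There is a $\beta$-plane $X_0$ in which $\beta$ is not a mirror. By irreducibility, some root outside $X_0$ is not orthogonal to $X_0$. Together with $X_0$, any such root spans a space meeting $\mathcal A$ in an irreducible configuration of rank three. By Proposition 6.3, this configuration is $A_3(k)$ or $C_3(p,q)$, and we may take $\beta$ proportional to $e_1-\sqrt k\,e_*$. Every $\beta$-plane lies in such a space.

In these two models the $\beta$-planes are as follows.

- In $A_3(k)$ there are two, both of type $(k;2)$, with heavy roots $(e_1-e_2)/\sqrt2$ and $(e_1-e_3)/\sqrt2$.
- In $C_3(p,q)$ there are two of type $(k;2)$, with heavy roots $(e_1\pm e_2)/\sqrt2$. There is also the plane spanned by $e_1$ and $e_3$, in which all multiplicities are less than $k$ or there are four roots.

Thus a root which is not a mirror is light, and none of its planes contains a root orthogonal to it. Consequently, whenever one of these models occurs in $\mathcal A$, its roots $e_i\pm e_j$ and $e_i$ are mirrors of all of $\mathcal A$.

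Choose $k$ maximal such that some $\beta$-plane has type $(k;2)$. Let $S$ be the set of heavy unit roots $\alpha$ of the $\beta$-planes of this type, with signs fixed by
$$\langle\alpha,\beta\rangle=\frac1{\sqrt{2k+2}}.$$
The plane of $\alpha\in S$ and any other $\beta$-plane span one of the two models. By maximality of $k$, the plane of $\alpha$ is not the third plane of $C_3(p,q)$. So the parameter of the model is $k$. In particular, distinct elements of $S$ have inner product $\frac12$ or $0$, and the value $0$ occurs only if some $\beta$-plane is not of type $(k;2)$.

Suppose first that all $\beta$-planes have type $(k;2)$. Then the Gram matrix of $S\cup\{\beta\}$ is that of the vectors $(e_1-e_j)/\sqrt2$ and $(e_1-\sqrt k\,e_*)/\sqrt{k+1}$ in a configuration $\mathcal C=A_r(k)$.

Suppose next that some $\beta$-plane $X$ is not of type $(k;2)$. With each $\alpha\in S$ it spans a copy of $C_3(p,q)$. The root $\varepsilon=e_1$ of this copy does not depend on $\alpha$. Indeed, it is the only mirror of $\mathcal A$ in $X$ with $\langle\varepsilon,\beta\rangle=1/\sqrt{k+1}$. For all $\alpha\in S$ we have
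$$\langle\alpha,\varepsilon\rangle=\frac1{\sqrt2},\qquad\sqrt2\,\varepsilon-\alpha\in S.$$
Only one unit vector has inner product $1/\sqrt2$ with both of the orthogonal unit vectors $\alpha$ and $\sqrt2\,\varepsilon-\alpha$. Hence $X$ is unique. Moreover $S=\{(\varepsilon\pm u_j)/\sqrt2\}$, where the $u_j$ are orthonormal and orthogonal to $\varepsilon$ and $\beta$. So $S$, $\varepsilon$ and $\beta$ lie in a configuration $\mathcal C=C_r(p,q)$.

In both cases, $\mathcal A$ and $\mathcal C$ have the same roots non-orthogonal to $\beta$, with the same multiplicities. Let $G$ be the group generated by the reflections in $S$, and in $\varepsilon$ if it is present. It preserves both $\mathcal A$ and $\mathcal C$, and $G\beta$ has the same span as $\mathcal C$.

A root which is not orthogonal to this span is non-orthogonal to some $g\beta$ with $g\in G$. It therefore belongs to $\mathcal A$ exactly when it belongs to $\mathcal C$, and with the same multiplicity. Since $\mathcal A$ is irreducible, $\mathcal A=\mathcal C$. This proves Theorem 1.3. ∎

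## 8. The trigonometric case

*Proof of Theorem 1.4.* As $t\to0$ we have $t^2u^{\rm tr}(tx)\to u^{\rm rat}(x)$. So $\mathcal A$ is a locus configuration, and Theorem 1.3 gives the directions and multiplicities of the roots. It remains to find their lengths.

Fix $\alpha$ and a generic $\xi\in\alpha^\perp$. Choose the signs of the other roots so that $\langle\beta,\xi\rangle>0$, and divide them into classes modulo $\mathbb Z\alpha$. The first locus condition reads
$$\sum_{\beta\ne\alpha}c_\beta\frac{\cosh\langle\beta,x\rangle}{\sinh^3\langle\beta,x\rangle}=0\quad\text{for }\langle\alpha,x\rangle\in i\pi\mathbb Z,\qquad c_\beta=k_\beta(k_\beta+1)\langle\beta,\beta\rangle\langle\alpha,\beta\rangle.$$

Distinct classes give distinct characters $e^{-2\langle\beta,x\rangle}$ of the group $\{x:\langle\alpha,x\rangle\in i\pi\mathbb Z\}$. Replace $x$ by $x+t\xi$ and let $t\to+\infty$. If some classes had $\sum c_\beta\ne0$, those among them with least $\langle\beta,\xi\rangle$ would give a linear relation between distinct characters. Hence

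$$\sum_{\beta\in C}c_\beta=0\qquad\text{for every class }C.\tag{8.1}$$

In particular, a root not orthogonal to $\alpha$ is never alone in its class.

In the Coxeter case, a plane containing non-orthogonal roots contains three, four or five roots. With three or four roots, exactly two of the other roots are not orthogonal to $\alpha$, so they lie in one class. With five roots, the multiplicities are equal. Within a class, $c_\beta$ is then proportional to $\cos\varphi/\sin^3\varphi$, where $\varphi$ is the angle between $\alpha$ and $\beta$. So (8.1) again places the roots at angles $\varphi$ and $\pi-\varphi$ in one class.

Roots of one class have the same component orthogonal to $\alpha$. Thus $r_\alpha\beta\in\pm\mathcal A$ and $\beta-r_\alpha\beta\in\mathbb Z\alpha$ for all roots $\alpha,\beta$. Hence $\pm\mathcal A$ is a reduced root system.

In the deformed cases, (8.1) shows that the roots of a plane containing exactly three roots satisfy $\pm\alpha\pm\beta\pm\gamma=0$. Up to a common factor, this fixes the lengths of all roots of $A_l(k)$, and of the roots $e_i\pm e_j$ and $e_i\pm\sqrt k\,e_l$ of $C_l(p,q)$.

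Finally, take $\alpha=e_i-\sqrt k\,e_l$ in $C_l(p,q)$. The plane of $e_i$ and $e_l$ contains two or three other roots, none of them orthogonal to $\alpha$. They must form a single class. So they are $e_i+\sqrt k\,e_l$, $2e_i$ and, if $q>0$, $2\sqrt k\,e_l$. ∎

## Appendix A. Estimates for the light sectors

*Proof of Lemma 4.2.* Let $x$ be the polar angle of a light line, and write $Q=\sin(\varphi-x)\,g$. By (3.1), $g'(x)=0$. Differentiating (3.2) at $x$ gives

$$N^2-V(x)=-\frac{Q'''(x)}{Q'(x)}=1+3\sum_{\varphi_j\ne x}\frac{k_j}{\sin^2(x-\varphi_j)}.$$

On a light sector of length $\gamma$, measured in radians, the function $V$ is convex. So it takes its maximum at an endpoint $x$. Since $Q$ has no zero inside the sector, Sturm's theorem gives $N^2-V(x)\le\pi^2/\gamma^2$. Therefore

$${\sum}'\frac{k_j}{\sin^2(x-\varphi_j)}\le F(\gamma):=\frac1{\gamma^2}\Big(\frac{\pi^2}3-\frac{\gamma^2}{\sin^2\gamma}\Big)-\frac13,\tag{A.1}$$

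where the sum omits the two sides of the sector. The function $F$ decreases on $(0,\pi/2]$, with $F(30^\circ)=23/3$ and $F(41^\circ)<3.8$.

(a) By Lemma 4.1(a), $x$ lies between two heavy lines, at distances $a,b$ with $a+b\le90^\circ$. Their contribution to (A.1) is at least
$$\frac2{\sin^2a}+\frac2{\cos^2a}\ge8>\frac{23}3.$$
Hence $\gamma<30^\circ$.

(b) If $\gamma\ge41^\circ$, then (A.1) gives $k+n-2\le3$, so the type is $(2;3)$. But then $\sin^2\gamma=3/8$ by (4.2), and $\gamma<38^\circ$.

(c) Let $\theta_1<\theta_2<\theta_3$ be the first three light lines after the heavy line $\varphi=0$. Since $n\ge4$, we have $\theta_3\le\pi-\theta_2$. So $V=k(k-1)/\sin^2\varphi$ is greater than $V(\theta_2)$ on $(\theta_1,\theta_2)$, and at most $V(\theta_2)$ on $(\theta_2,\theta_3)$. Sturm's theorem gives $\theta_2-\theta_1>\theta_3-\theta_2$. ∎

## Appendix B. Affine hyperplanes

Definition 1.2 also makes sense for the potential $\sum_Hk_H(k_H+1)\operatorname{dist}(x,H)^{-2}$ of a finite set of real affine hyperplanes, where parallel hyperplanes are allowed.

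**Proposition B.1.** *The hyperplanes of a real affine locus configuration have a common point.*

*Proof.* In the analogue of (2.1) for $H$, the constant terms come from hyperplanes parallel to $H$. These terms, and each group of terms with a common pole, sum to zero separately. For an outermost hyperplane of a parallel family, the constant terms with $j=1$ all have the same sign. So no two hyperplanes are parallel. Moreover, the hyperplanes through any affine subspace of codimension two form a planar locus configuration.

Consider the hyperplanes whose normals lie in a given plane, viewed as pairwise non-parallel lines in $\mathbb R^2$. The exterior angles of an unbounded region add up to less than $180^\circ$, and each is at least $90^\circ$ by Lemma 4.1(a). So each unbounded region has one vertex. Adjacent unbounded regions share this vertex, and hence all these lines are concurrent.

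By Lemma 2.1, the translates of the hyperplanes through $0$ therefore form a locus configuration. We may assume that its roots span $\mathfrak a$. The inward normals of any of its regions have non-positive mutual inner products, by Lemma 4.1(a), and lie in an open half-space. So they form a basis, and the corresponding affine hyperplanes meet in a single point.

For an adjacent region, each normal lies in the span of the common wall's normal and one other normal of the first region. By the previous paragraph, the corresponding affine hyperplanes pass through the same point. Passing from region to region proves the claim. ∎

## References

[BC] Yu. Berest and O. Chalykh, Deformed Calogero–Moser operators and ideals of rational Cherednik algebras, *Comm. Math. Phys.* 400 (2023).

[BL] Yu. Berest and I. Lutsenko, Huygens' principle in Minkowski spaces and soliton solutions of the Korteweg–de Vries equation, *Comm. Math. Phys.* 190 (1997).

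[BOP] T. Branson, G. Ólafsson and A. Pasquale, The Paley–Wiener theorem for the Jacobi transform and the local Huygens' principle for root systems with even multiplicities, *Indag. Math.* 16 (2005).

[C1] O. Chalykh, Darboux transformations for multidimensional Schrödinger operators, *Russian Math. Surveys* 53 (1998).

[C2] O. Chalykh, Algebro-geometric Schrödinger operators in many dimensions, *Philos. Trans. Roy. Soc. A* 366 (2008).

[CFV1] O. Chalykh, M. Feigin and A. Veselov, New integrable generalizations of Calogero–Moser quantum problem, *J. Math. Phys.* 39 (1998).

[CFV2] O. Chalykh, M. Feigin and A. Veselov, Multidimensional Baker–Akhiezer functions and Huygens' principle, *Comm. Math. Phys.* 206 (1999).

[CV1] O. Chalykh and A. Veselov, Commutative rings of partial differential operators and Lie algebras, *Comm. Math. Phys.* 126 (1990).

[CV2] O. Chalykh and A. Veselov, Locus configurations and ∨-systems, *Phys. Lett. A* 285 (2001).

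[DG] J. J. Duistermaat and F. A. Grünbaum, Differential equations in the spectral parameter, *Comm. Math. Phys.* 103 (1986).

[FJ] M. Feigin and D. Johnston, A class of Baker–Akhiezer arrangements, *Comm. Math. Phys.* 328 (2014).

[H] G. Heckman, A remark on the Dunkl differential-difference operators, in *Harmonic Analysis on Reductive Groups*, Birkhäuser, 1991.

[M] G. Muller, 2D locus configurations and the trigonometric Calogero–Moser system, *J. Nonlinear Math. Phys.* 18 (2011).

[OP] G. Ólafsson and A. Pasquale, A Paley–Wiener theorem for the Θ-hypergeometric transform: the even multiplicity case, *J. Math. Pures Appl.* 83 (2004); arXiv:math/0304361.

[Op] E. Opdam, Root systems and hypergeometric functions III, IV, *Compositio Math.* 67 (1988).

[P] D. Panov, Real line arrangements with the Hirzebruch property, *Geom. Topol.* 22 (2018).

[W] G. N. Watson, *A Treatise on the Theory of Bessel Functions*, 2nd ed., Cambridge University Press, 1944.
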